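\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\Hh}{\dot{H}^{\frac12}}
\newcommand{\Dh}{|\nabla|^{\frac12}}
\newcommand{\ul}{u_{\mathrm{lin}}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[A polynomial bound for the $\dot H^{\frac12}$-critical NLS]{A polynomial spacetime bound for the defocusing $\dot H^{\frac12}$-critical nonlinear Schr\"odinger equation in $\R^3$}
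\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing cubic nonlinear Schr\"odinger equation in three dimensions with arbitrary data in the critical space $\Hh(\R^3)$. We prove that a solution whose critical norm stays below $A\ge2$ has critical Strichartz norms at most $A^C$, where $C$ is an absolute constant. Consequently, if a solution blows up or fails to scatter, the running maximum of its critical norm grows at least like a power of a logarithm. No symmetry is assumed, and the proof uses neither concentration compactness nor induction on energy.
\end{abstract}
\maketitle

\section{Introduction}

Consider the defocusing nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{pNLS}
i\partial_t u+\Delta u=|u|^{p-1}u,\qquad u:\R_t\times\R^d_x\to\C .
\end{equation}
The rescaling $u\mapsto\lambda^{\frac2{p-1}}u(\lambda^2t,\lambda x)$ preserves both the equation and the $\dot H^{s_c}$ norm, where $s_c=\frac d2-\frac2{p-1}$. Small data in $\dot H^{s_c}$ lead to global, scattering solutions \cite{CW}. The large data theory at this regularity is organized around the inequality
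\begin{equation}\label{intro Psi}
\|u\|_{L_{t,x}^{\frac{2(d+2)}{d-2s_c}}(I\times\R^d)}\le\Psi\big(\|u\|_{L^\infty_t\dot H^{s_c}_x(I\times\R^d)}\big).
\end{equation}
When $s_c=0$ or $s_c=1$, the norm on the right is controlled by the conserved mass or energy,
\[
\int_{\R^d}|u|^2\,dx,\qquad E(u)=\int_{\R^d}\frac12|\nabla u|^2+\frac1{p+1}|u|^{p+1}\,dx .
\]
For other values of $s_c$ its finiteness is taken as a hypothesis.

For $s_c=1$ and $d=3$, the inequality \eqref{intro Psi} is due to Bourgain \cite{B1} for radial solutions and to Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT2} in general. Induction on energy produces a function $\Psi$ of enormous growth, which Tao \cite{T1} reduced to an exponential in the radial case. Bulut \cite{Bu} obtained an exponential bound for a radial energy-supercritical problem. The concentration compactness and rigidity method of Kenig and Merle \cite{KM1} proceeds by contradiction and gives no explicit $\Psi$. It underlies Dodson's solution of the mass-critical problem \cite{D1,D2}.

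Kenig and Merle \cite{KM2} were also the first to prove \eqref{intro Psi} at a regularity with no conservation law, namely $s_c=\frac12$ and $d=3$. Murphy \cite{Mu} treated $s_c=\frac12$ in dimensions $d\ge4$, and Yu \cite{Y} treated $d=2$. For other intercritical exponents in three dimensions see \cite{P1}. Unconditional results have appeared recently. Su and Zhao \cite{SZ} proved scattering for the cubic equation in $H^s(\R^3)$ for every $s>\frac12$, and \cite{P2} contains two-dimensional results at almost critical regularity. Chen, Shen, Su, Wu and Zhao \cite{CSSWZ} proved scattering for radial data in $\Hh(\R^3)$.

These works leave open the true size of $\Psi$. The examples we know require only a power, whereas the explicit upper bounds we know for general data in a critical Sobolev space are exponential or worse. We show that a power is the correct answer for the equation of \cite{KM2},
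\begin{equation}\label{NLS}
\begin{cases}
i\partial_tu+\Delta u=|u|^2u,\\
u(0,x)=u_0(x)\in\Hh(\R^3).
\end{cases}
\end{equation}

\begin{thm}[Main theorem]\label{thm Main}
There is an absolute constant $C$ with the following property. If $A\ge2$ and $u:I\times\R^3\to\C$ is a solution to \eqref{NLS} with $\|u\|_{L^\infty_t\Hh_x(I\times\R^3)}\le A$, then
\begin{equation}\label{eq Main}
\|u\|_{L^5_{t,x}(I\times\R^3)}+\|u\|_{L^8_tL^4_x(I\times\R^3)}+\big\|\Dh u\big\|_{L^2_tL^6_x(I\times\R^3)}\le A^C .
\end{equation}
\end{thm}

As far as we know, this is the first instance of \eqref{intro Psi} with a polynomial $\Psi$. It contains the theorem of \cite{KM2}, which is not used in the proof. It also allows the hypothesis of boundedness in that theorem to be relaxed to slow growth.

\begin{cor}[Growth of the critical norm]\label{cor Growth}
There is an absolute constant $c>0$ with the following property. Let $u$ be a solution to \eqref{NLS} with maximal forward lifespan $[0,T_{max})$.
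\begin{enumerate}[(i)]
\item If $T_{max}<\infty$, then $\|u\|_{L^\infty_t\Hh_x([0,t]\times\R^3)}\ge|\log(T_{max}-t)|^c$ for all $t$ close to $T_{max}$.
\item If $T_{max}=\infty$ and $u$ does not scatter, then $\|u\|_{L^\infty_t\Hh_x([0,t]\times\R^3)}\ge(\log t)^c$ for all large $t$.
\end{enumerate}
\end{cor}

The rate in (i) has the same form as that of Merle and Rapha\"el \cite{MR} for radial, finite energy solutions of the focusing equation.

\begin{rmk}
Some power of $A$ is necessary in \eqref{eq Main}. Take $u_0=a\phi$ with $\phi\neq0$ a Schwartz function and $a$ large. By the local theory in $H^2$, the function $u/a$ stays close to $\phi$ for a time comparable to $a^{-2}$. On that interval $A\sim a$ and $\|u\|_{L^5_{t,x}}^5\gtrsim a^3$. We have not tried to optimize $C$.

We stress two things that are not proved here. We do not remove the a priori bound on the critical norm. We also do not treat the two-dimensional quintic equation of \cite{Y}, for which our argument is exactly borderline; see Remark \ref{rmk 2D}.
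\end{rmk}

Let us explain where exponential losses come from. Think of $u$ as a succession of bubbles, where a bubble of frequency $N$ lives for a time $N^{-2}$. The left side of \eqref{eq Main} counts the bubbles. The interaction Morawetz estimate counts them with weight $N^{-1}$. It therefore permits a binary tree, in which each bubble generates two bubbles of twice its frequency. The bound on the critical norm limits the depth of the tree to a power of $A$, and such a tree has exponentially many vertices.

We exclude the tree by means of the energy, although the energy of $u$ may be infinite. A bubble of frequency $N$ has potential energy comparable to $N$. A bubble of much lower frequency cannot supply this, so the energy must arrive as radiation. A double Duhamel estimate shows that the radiation emitted by earlier bubbles is too dispersed to be absorbed. Hence a bubble which is not preceded by one of higher frequency must be fed by the free evolution of the initial data. By the Strichartz inequality this happens only polynomially often.

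Several ingredients are borrowed. Using a Morawetz estimate to locate a quiet time, and the dispersive estimate to control the past, goes back to Lin and Strauss \cite{LS}; see also \cite{B1,T1}. The interaction Morawetz estimate and its frequency localization are from \cite{CKSTT1,CKSTT2}. Measuring the energy of the nonlinear part of a rough solution is an idea of Bourgain \cite{B2,B3}, and the energy of a frequency truncation is the basis of the $I$-method \cite{CKSTT1}. The double Duhamel trick comes from \cite{CKSTT2,T2,KV2}. We control the energy flux by the commutator argument of Constantin, E and Titi \cite{CET}. Tracing bubbles backward in time, as a quantitative substitute for compactness, is in the spirit of Tao's work on the Navier--Stokes equations \cite{T3}.

\subsection{A more formal outline of the proof}

\begin{defn}[Solution and scattering]
A function $u:I\times\R^3\to\C$ is a \emph{solution} if it lies in $C_t\Hh_x\cap L^5_{t,x}$ on compact subintervals of $I$ and
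\[
u(t)=e^{i(t-t_0)\Delta}u(t_0)-i\int_{t_0}^te^{i(t-s)\Delta}F(u(s))\,ds,\qquad F(u):=|u|^2u,
\]
for all $t,t_0\in I$. It \emph{scatters} forward in time if $\sup I=\infty$ and $e^{-it\Delta}u(t)$ converges in $\Hh$ as $t\to\infty$.
\end{defn}

We write $X\lesssim Y$ for $X\le CY$, and $X\lessapprox Y$ for $X\le A^CY$, with $C$ an absolute constant. By Section \ref{sec Local}, it is enough to prove Theorem \ref{thm Main} under the assumption
\begin{equation}\label{eq Standing}
I\text{ is compact},\qquad u\in C(I;H^k)\text{ for all }k,\qquad A\ge2\text{ is an integer}.
\end{equation}
We assume this, together with $\|u\|_{L^\infty_t\Hh_x}\le A$, until the end of Section \ref{sec Cascade}. Put
\[
\ul(t)=e^{i(t-\inf I)\Delta}u(\inf I),\qquad \eta=c_0A^{-5},\qquad\delta=c_0A^{-8},
\]
where $c_0$ is the reciprocal of a sufficiently large absolute integer.

\begin{defn}[Active pairs and calm intervals]
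A pair $(t,N)\in I\times2^{\mathbb Z}$ is \emph{active} if $\|P_Nu(t)\|_{L^\infty_x}\ge\eta N$. A frequency is active if it belongs to an active pair. An interval $J\subset I$ is \emph{calm} if every active pair $(t,N)$ with $t$ interior to $J$ satisfies $N\le|J|^{-1/2}$.
\end{defn}

The norms in \eqref{eq Main} are $\lessapprox1$ on a calm interval (Proposition \ref{prop Calm}). Our task is thus to divide $I$ into $A^C$ calm intervals. The central step is the following.

\begin{thm}[Impossibility of spontaneous concentration]\label{thm Key}
There is a dyadic number $D$ with $2\le D\lessapprox1$ such that, with $M=D^{24}$, every active pair $(t,N)$ satisfies at least one of the following:
\begin{enumerate}[(i)]
\item $t-\inf I<2M^2N^{-2}$;
\item there is an active pair $(t',N')$ with $N'>N$ and $t'\in[t-2M^2N^{-2},t]$;
\item $\|P_{\le MN}\ul(t')\|_{L^\infty_x}>N/M$ for some $t'\in I\cap[t-4DN^{-2},t]$.
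\end{enumerate}
\end{thm}

From it we deduce a description of all the active pairs.

\begin{thm}[Impossibility of long cascades]\label{thm Structure}
There are a set $\TT\subset I$ with $\#\TT\lessapprox1$ and an integer $B\lessapprox1$ such that
\begin{equation}\label{eq Location}
\dist(t,\TT)\le BN^{-2}\qquad\text{for every active pair }(t,N).
\end{equation}
Moreover, the number of active frequencies is $\lessapprox1$.
\end{thm}

Section \ref{sec Prelim} lists the standard estimates that we use. Section \ref{sec Morawetz} contains the Morawetz estimate, and Section \ref{sec Calm} treats calm intervals. Theorem \ref{thm Key} is proved in Section \ref{sec Key}. Theorems \ref{thm Structure} and \ref{thm Main} follow in Section \ref{sec Cascade}, and Corollary \ref{cor Growth} in Section \ref{sec Growth}.

\section{Preliminaries}\label{sec Prelim}

We write $\langle f,g\rangle=\int f\bar g\,dx$, $\|f\|_r=\|f\|_{L^r(\R^3)}$ and $\tau_yf=f(\cdot-y)$. Spacetime norms over $J\times\R^3$ are denoted by $L^q_tL^r_x(J)$. We abbreviate $F(u)$ to $F$.

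\subsection{Littlewood--Paley theory}
Fix a smooth radial nonincreasing function $\varphi$ with $\varphi=1$ on $|\xi|\le1$ and $\varphi=0$ on $|\xi|\ge2$. For $N\in2^{\mathbb Z}$ let $P_{\le N}$ be the multiplier with symbol $\varphi(\xi/N)$. Its convolution kernel $k_N$ is real and has integral one. Set $P_N=P_{\le N}-P_{\le N/2}$ and $P_{>N}=1-P_{\le N}$, and write $u_N=P_Nu$, and so on. The Sobolev and Bernstein inequalities and the equation give, at each time,
\begin{equation}\label{eq Basic}
\|u\|_3\lesssim A,\qquad\|F\|_1\lesssim A^3,\qquad\|u_{\le N}\|_\infty\lesssim AN,\qquad\|\partial_tu_N\|_\infty\lesssim A^3N^3 .
\end{equation}

Since $\|u_N\|_\infty\lesssim N^{3/4}\|u\|_4$, the last bound has the following consequence. If $(t,N)$ is active, then $\|u(t')\|_4^4\gtrapprox N$ whenever $|t'-t|\le c\eta A^{-3}N^{-2}$. We introduce the notation
\[
m(J)=\int_J\|u(t)\|_4^4\,dt .
\]
Then, for intervals $J\subset I$,
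\begin{equation}\label{eq Bubble}
m(J)\gtrapprox N^{-1}\qquad\text{if $(t,N)$ is active, $t\in J$ and $|J|\ge N^{-2}$.}
\end{equation}

\subsection{Estimates from harmonic analysis}
We use the fractional product rule \cite{ChW}, and the Hardy inequalities
\[
\int\frac{|f(x)|^2}{|x-y|}\,dx\lesssim\|f\|_{\Hh}^2,\qquad\int\frac{|f(x)|^2}{|x-y|^2}\,dx\lesssim\|\nabla f\|_2^2 .
\]
We also use the following bound from \cite{CKSTT1}, which is uniform in $y$:
\begin{equation}\label{eq Momentum}
\Big|\int\frac{x-y}{|x-y|}\cdot\im(\bar f\nabla f)(x)\,dx\Big|\lesssim\|f\|_{\Hh}^2 .
\end{equation}

\subsection{Strichartz estimates}
Recall the dispersive estimates
\begin{equation}\label{eq Disp}
\|e^{it\Delta}f\|_\infty\lesssim|t|^{-3/2}\|f\|_1,\qquad\|e^{it\Delta}f\|_4\lesssim|t|^{-3/4}\|f\|_{4/3}.
\end{equation}
If $\hat f$ is supported in $|\xi|\lesssim K$, we also have $\|e^{it\Delta}f\|_\infty\lesssim K^3\|f\|_1$. The Strichartz estimates \cite{KT} hold for all pairs $(q,r)$ with $\frac2q+\frac3r=\frac32$ and $2\le q\le\infty$. With Sobolev embedding they bound the left side of \eqref{eq Main} by a multiple of
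\begin{equation}\label{eq Str}
A+\big\|\Dh F\big\|_{L^1_tL^2_x(I)},
\end{equation}
and they give $\|e^{it\Delta}f\|_{L^4_{t,x}}\lesssim\|f\|_{\dot H^{1/4}}$.

The next lemma is the second estimate in \eqref{eq Disp} combined with the Hardy--Littlewood--Sobolev inequality in time; compare \cite{Ka}.

\begin{lem}\label{lem Kato}
Let $q\in\{4,8\}$, and suppose $|f|\le V|g|$ on $J\times\R^3$. Then
\[
\Big\|\int_{\inf J}^te^{i(t-s)\Delta}f(s)\,ds\Big\|_{L^q_tL^4_x(J)}\lesssim\|V\|_{L^4_tL^2_x(J)}\|g\|_{L^q_tL^4_x(J)} .
\]
\end{lem}

\begin{lem}[Bilinear estimate \cite{B2,KV1}]\label{lem Bilinear}
For dyadic $K\le N$,
\[
\|(e^{it\Delta}f_K)(e^{it\Delta}g_N)\|_{L^2_{t,x}(\R)}\lesssim KN^{-1/2}\|f_K\|_2\|g_N\|_2 .
\]
\end{lem}

\subsection{Local theory and stability}\label{sec Local}
We need the following standard facts \cite{CW,KM2}. Each $u_0\in\Hh$ generates a unique maximal solution. If its $L^5_{t,x}$ norm on $[0,T_{max})$ is finite, then $T_{max}=\infty$ and it scatters. Next, let $u$ be a solution on a compact interval $I$, and let Schwartz functions converge to $u(\inf I)$ in $\Hh$. Then the corresponding solutions eventually exist on $I$, belong to $C(I;H^k)$ for all $k$, and converge to $u$ in $C_t\Hh_x\cap L^5_{t,x}$.

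By exhaustion and lower semicontinuity of the norms, it follows that Theorem \ref{thm Main} need only be proved under \eqref{eq Standing}. In that case there are only finitely many active frequencies. None of our constants depends on the $H^k$ norms of $u$.

\section{A frequency-localized interaction Morawetz estimate}\label{sec Morawetz}

We localize at the frequency $|J|^{-1/2}$ determined by the length of the time interval. The errors are then bounded at each fixed time, and no long time Strichartz estimate is needed.

\begin{prop}\label{prop Morawetz}
For every interval $J\subset I$ we have $m(J)\lesssim A^6|J|^{1/2}$.
\end{prop}

\begin{proof}
Rescale so that $|J|=1$. Let $l=u_{\le1}$ and $v=u-l$. Then
\[
i\partial_tv+\Delta v=\NN:=F-P_{\le1}F,\qquad\|v\|_2+\|l\|_4+\|l\|_\infty+\|\nabla l\|_\infty\lesssim A .
\]
Put $b_y(x)=\frac{x-y}{|x-y|}$, $\{f,g\}=\re(f\nabla\bar g-g\nabla\bar f)$, and
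\[
\mathcal M(t)=2\iint|v(y)|^2\,b_y(x)\cdot\im(\bar v\nabla v)(x)\,dx\,dy .
\]
The interaction Morawetz inequality for a forced equation \cite[Section 10]{CKSTT2} states that
\begin{equation}\label{eq IM}
\begin{aligned}
\mathcal M'(t)\ge{}&8\pi\int|v|^4\,dx+2\iint|v(y)|^2\,b_y(x)\cdot\{\NN,v\}(x)\,dx\,dy\\
&+4\iint\im(\bar v\NN)(y)\,b_y(x)\cdot\im(\bar v\nabla v)(x)\,dx\,dy .
\end{aligned}
\end{equation}
By \eqref{eq Momentum}, $|\mathcal M|\lesssim A^4$. The function $\im(\bar v\NN)=-\im(\bar lF)-\im(\bar vP_{\le1}F)$ has $L^1$ norm $O(A^4)$. So the last term in \eqref{eq IM} is $O(A^6)$.

For the middle term, write
\[
\{\NN,v\}=\{F,u\}-\{F,l\}+\{v,P_{\le1}F\},\qquad\{F,u\}=-\tfrac12\nabla|u|^4 .
\]
We have $\{f,g\}=2\re(f\nabla\bar g)-\nabla\re(f\bar g)$ and $\operatorname{div}b_y=2/|x-y|$. Integration by parts and Hardy's inequality give
\[
\int b_y\cdot\{\NN,v\}\,dx\ge\int\frac{|u|^4-2|l||u|^3}{|x-y|}\,dx-2\|F\|_1\|\nabla l\|_\infty-C\|v\|_2\|\nabla P_{\le1}F\|_2 .
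\]
Since $|u|^4-2|l||u|^3\ge-|l|^2|u|^2$, a second use of Hardy's inequality bounds the right side below by $-CA^4$. Hence $8\pi\int|v|^4\le\mathcal M'+CA^6$. Integrating over $J$ completes the proof.
\end{proof}

\section{Estimates on calm intervals}\label{sec Calm}

We measure the nonlinearity through the quantities
\[
h_N(t)=N\|P_NF(t)\|_1,\qquad H(J)=\sup_N\int_Jh_N(t)\,dt .
\]
Thus $H$ controls a full derivative of $F$, although we control only half a derivative of $u$.

\begin{prop}\label{prop Calm}
Let $J$ be calm. Then:
\begin{enumerate}[(i)]
\item $\|u\|_{L^8_tL^4_x(J')}^2\lesssim c_0^{1/4}$ for every interval $J'\subset J$ with $|J'|\le2\delta|J|$, with a constant independent of $c_0$;
\item $\|\Dh F\|_{L^1_tL^2_x(J)}\lessapprox1$;
\item $H(J)\lessapprox|J|^{1/2}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $N_0$ be the largest dyadic number not exceeding $|J|^{-1/2}$. For $J'$ as in (i), let $X$ be the norm of $\Dh u$ in $L^2_tL^6_x\cap L^{8/3}_tL^4_x(J')$. By Bernstein's inequality,
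\[
\|u_{\le N_0}\|_{L^4_tL^6_x(J')}\lesssim A\delta^{1/4}.
\]
Let $u^*$ be the Hardy--Littlewood maximal function of $\Dh u$. For $N>N_0$, calmness gives $|u_N|\lesssim\min(\eta N,N^{-1/2}u^*)$. Summing in $N$, we get $|u_{>N_0}|\lesssim\eta^{1/3}(u^*)^{2/3}$. Therefore
\[
\|u\|_{L^4_tL^6_x(J')}\lesssim A\delta^{1/4}+\eta^{1/3}X^{2/3}.
\]
On the other hand, the Strichartz estimates and the product rule give
\[
X\lesssim A+\big\|\Dh F\big\|_{L^1_tL^2_x(J')},\qquad\big\|\Dh F\big\|_{L^1_tL^2_x(J')}\lesssim\|u\|_{L^4_tL^6_x(J')}^2X .
\]
For small $c_0$, a continuity argument yields $X\lesssim A$ and $\|u\|_{L^4_tL^6_x(J')}\lesssim c_0^{1/4}A^{-1}$. Now (i) follows from $\|u\|_4^2\le\|u\|_3\|u\|_6$. We obtain (ii) by summing over $\delta^{-1}$ subintervals.

For (iii), set
\[
a_K=K^{1/2}\big(\|u_K(\inf J)\|_2+\|P_KF\|_{L^1_tL^2_x(J)}\big).
\]
By (ii) and Minkowski's inequality, $\sum_Ka_K^2\lessapprox1$. Duhamel's formula and Lemma \ref{lem Bilinear} give
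\[
\|u_K\|_{L^2_{t,x}(J)}\le|J|^{1/2}K^{-1/2}a_K,\qquad\|u_Ku_{K'}\|_{L^2_{t,x}(J)}\lesssim\frac{K^{1/2}}{K'}a_Ka_{K'}\quad(K\le K').
\]
In the Littlewood--Paley expansion of $P_NF$, the largest frequency is at least $N/16$. Hence
\begin{align*}
\|P_NF\|_{L^1_{t,x}(J)}&\lesssim\sum_{\substack{K_1\le K_2\le K_3\\K_3\ge N/16}}\|u_{K_2}\|_{L^2_{t,x}(J)}\|u_{K_1}u_{K_3}\|_{L^2_{t,x}(J)}\\
&\lesssim|J|^{1/2}\sum_{K_1\le K_2}\Big(\frac{K_1}{K_2}\Big)^{1/2}a_{K_1}a_{K_2}\sum_{K_3\ge N/16}\frac{a_{K_3}}{K_3}\lessapprox\frac{|J|^{1/2}}N .\qedhere
\end{align*}
\end{proof}

\section{Impossibility of spontaneous concentration}\label{sec Key}

In this section we prove Theorem \ref{thm Key}. Let $D$ be a large dyadic number, to be chosen at the end, and set
\[
L=D^8,\qquad M=L^3=D^{24}.
\]
\emph{In this section only}, $X\lessapprox Y$ means $X\le(A\log D)^CY$ with $C$ absolute.

Suppose that an active pair satisfies none of the three alternatives. After a time translation and a dyadic rescaling, we may take it to be $(0,1)$. Then $W:=[-2M^2,0]$ is contained in $I$, and
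\begin{gather}
N\le1\quad\text{for every active pair $(t,N)$ with $t\in W$},\label{eq Top}\\
\|P_{\le M}\ul(t)\|_\infty\le M^{-1}\quad\text{for }t\in[-4D,0].\label{eq NoFuel}
\end{gather}
By \eqref{eq Top}, every subinterval of $W$ of length at most one is calm.

Let $\ell(t)=e^{i(t+2M^2)\Delta}u(-2M^2)$. The difference $\ell-\ul$ is the Duhamel integral over $[\inf I,-2M^2]$. So \eqref{eq Basic}, \eqref{eq Disp} and \eqref{eq NoFuel} give
\begin{equation}\label{eq ell}
\|P_{\le M}\ell(t)\|_\infty\lesssim A^3M^{-1}\qquad\text{for }t\in[-4D,0].
\end{equation}

\subsection{A first bound for the nonlinearity}
Given an interval $J\subset W$, bisect it repeatedly, stopping at each calm interval. The process ends by \eqref{eq Top}. Let $n_G(J)$ be the number of non-calm intervals of length $G$ that occur. Here $G>1$ ranges over the numbers $2^{-k}|J|$. By Proposition \ref{prop Calm}(iii),
\begin{equation}\label{eq Bisect}
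H(J)\lessapprox|J|^{1/2}+\sum_Gn_G(J)\,G^{1/2}.
\end{equation}

\begin{lem}\label{lem H}
For every interval $J\subset W$,
\[
H(J)\lessapprox|J|^{1/2}(1+m(J))^{1/2}\lessapprox|J|^{1/2}+|J|^{3/4}.
\]
\end{lem}

\begin{proof}
A non-calm interval $Q\subset W$ contains the time of an active pair whose frequency satisfies $|Q|^{-1/2}<N\le1$. So $m(Q)\gtrapprox1$ by \eqref{eq Bubble}. It follows that $n_G(J)\lessapprox\min(|J|/G,m(J))$. Inserting this in \eqref{eq Bisect} and summing two geometric series gives the first inequality. The second is Proposition \ref{prop Morawetz}.
\end{proof}

\subsection{Additional regularity and the energy flux}
The Strichartz estimates give $u$ a quarter of a derivative in $L^4_{t,x}$. Under the present hypotheses it has three quarters, up to frequency $L$.

\begin{lem}\label{lem Smooth}
For every interval $J\subset[-3D,0]$ of length one and every $y\in\R^3$,
\begin{equation}\label{eq Smooth}
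\|\tau_yu-u\|_{L^4_{t,x}(J)}\lessapprox|y|^{3/4}+L^{-3/4}.
\end{equation}
\end{lem}

\begin{proof}
Let $t_j=-4D+j\delta$ and $J_j=[t_j,t_{j+1}]$ for $0\le j<4D/\delta$. Put $x_j=\|\tau_yu-u\|_{L^4_{t,x}(J_j)}$. For $j\ge1$ and $t\in J_j$, write $u=\ell+z_j+r_j$, where
\[
z_j(t)=-i\int_{-2M^2}^{t_{j-1}}e^{i(t-s)\Delta}F(s)\,ds,\qquad r_j(t)=-i\int_{t_{j-1}}^te^{i(t-s)\Delta}F(s)\,ds .
\]

\noindent$\bullet$ \textbf{The free wave.}
The Strichartz estimate gives $\|P_{>M}\ell\|_{L^4_{t,x}}\lesssim AM^{-1/4}$. For the low frequencies we use \eqref{eq ell} and $\|f\|_4\le\|f\|_3^{3/4}\|f\|_\infty^{1/4}$. Together these show that
\[
\|\ell\|_{L^4_{t,x}(J_j)}\lessapprox M^{-1/4}=L^{-3/4}.
\]

\noindent$\bullet$ \textbf{The distant past.}
Since $z_j(t)=e^{i(t-t_{j-1})\Delta}u(t_{j-1})-\ell(t)$, we have $\|P_Nz_j(t)\|_2\lesssim AN^{-1/2}$. In the integral defining $z_j$ we have $t-s\ge\delta$. Decompose it dyadically according to $t-s\sim\rho$. By \eqref{eq Disp} and Lemma \ref{lem H},
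\[
\|P_Nz_j(t)\|_\infty\lessapprox N^{-1}\sum_{\rho\gtrsim\delta}\rho^{-3/2}\big(\rho^{1/2}+\rho^{3/4}\big)\lessapprox N^{-1}.
\]
Interpolation gives $\|P_Nz_j(t)\|_4\lessapprox N^{-3/4}$. Therefore
\[
\|\tau_yz_j(t)-z_j(t)\|_4\lessapprox\sum_N\min(1,N|y|)N^{-3/4}\lesssim|y|^{3/4}.
\]

\noindent$\bullet$ \textbf{The recent past.}
We have $|\tau_yF-F|\lesssim(|u|^2+|\tau_yu|^2)|\tau_yu-u|$. The interval $J_{j-1}\cup J_j$ has length $2\delta$ and lies in a calm interval of length one. By Lemma \ref{lem Kato} and Proposition \ref{prop Calm}(i), if $c_0$ is small enough then
\[
\|\tau_yr_j-r_j\|_{L^4_{t,x}(J_j)}\le\tfrac14(x_{j-1}+x_j).
\]

Combining the three bounds, we find that
\[
x_j\le\tfrac13x_{j-1}+(A\log D)^C\big(|y|^{3/4}+L^{-3/4}\big).
\]
Also $x_0\lessapprox1$ by Proposition \ref{prop Morawetz}. If $J_j\subset[-3D,0]$, then $j\ge D$, so $3^{-j}\le L^{-3/4}$ for large $D$. Hence $x_j\lessapprox|y|^{3/4}+L^{-3/4}$ for these $j$. Summing over the $O(\delta^{-1})$ such intervals that cover $J$ proves the lemma.
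\end{proof}

Set $U=P_{\le L}u$. Because $\frac34>\frac23$, the regularity just obtained makes the energy of $U$ almost constant.

\begin{lem}\label{lem Flux}
We have $\displaystyle\int_{-3D}^0\Big|\frac d{dt}E(U(t))\Big|\,dt\lessapprox D^{-1}$.
\end{lem}

\begin{proof}
From $i\partial_tU+\Delta U=P_{\le L}F(u)$ we obtain
\begin{equation}\label{eq dE}
\frac d{dt}E(U)=\re\big\langle\partial_tU,\,F(U)-P_{\le L}F(u)\big\rangle .
\end{equation}
Let $J\subset[-3D,0]$ have length one. All spacetime norms in this proof are over $J$. By Proposition \ref{prop Morawetz}, $\|u\|_{L^4_{t,x}}\lessapprox1$. Averaging \eqref{eq Smooth} against $k_N$ gives
\begin{equation}\label{eq Tail}
\|u_{>N}\|_{L^4_{t,x}}\lessapprox N^{-3/4}\qquad\text{for }N\le L .
\end{equation}

Since $P_NF(u_{\le N/16})=0$, Bernstein's and H\"older's inequalities give
\[
\|P_NF(u)\|_4\lesssim N^2\|F(u)-F(u_{\le N/16})\|_{12/11}\lesssim A^2N^2\|u_{>N/16}\|_4 .
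\]
The same bound holds for $\|\Delta u_N\|_4$. Summing over $N\le L$, we get
\begin{equation}\label{eq Ut}
\|\partial_tU\|_{L^4_{t,x}}\lessapprox L^{5/4}.
\end{equation}

Let $dF$ denote the real differential of $F:\C\to\C$. Because $\int k_L(y)(\tau_yu-U)\,dy=0$,
\[
P_{\le L}F(u)-F(U)=\int k_L(y)\big[F(\tau_yu)-F(U)-dF(U)(\tau_yu-U)\big]\,dy .
\]
The bracket is $O\big((|\tau_yu|+|U|)|\tau_yu-U|^2\big)$. By \eqref{eq Smooth} and \eqref{eq Tail},
\[
\|P_{\le L}F(u)-F(U)\|_{L^{4/3}_{t,x}}\lessapprox\int|k_L(y)|\big(|y|^{3/4}+L^{-3/4}\big)^2\,dy\lesssim L^{-3/2}.
\]
Together with \eqref{eq dE} and \eqref{eq Ut}, this bounds the variation of $E(U)$ on $J$ by $\lessapprox L^{-1/4}=D^{-2}$. It remains to sum over $3D$ intervals.
\end{proof}

\subsection{A double Duhamel estimate for the potential energy}

\begin{prop}\label{prop Double}
Let $(t_1,N)$ be active, let $G\ge1$, and suppose that $J=[t_1-G,t_1]\subset[-3D,0]$. Then
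\begin{equation}\label{eq Double}
N\lessapprox G^{-1/2}+G^{-3/4}H(J).
\end{equation}
\end{prop}

\begin{proof}
\textbf{Step 1: Comparison with a free wave.}
For $\sigma\in J$ let $w_\sigma(t)=e^{i(t-\sigma)\Delta}U(\sigma)$. Expanding $\|\nabla(U-w_\sigma)(t_1)\|_2^2\ge0$ gives
\[
\tfrac12\|\nabla U(t_1)\|_2^2\ge\re\langle\nabla U(t_1),\nabla w_\sigma(t_1)\rangle-\tfrac12\|\nabla U(\sigma)\|_2^2 .
\]
By the equation for $U$,
\[
\langle\nabla U(t_1),\nabla w_\sigma(t_1)\rangle=\|\nabla U(\sigma)\|_2^2-i\int_\sigma^{t_1}\langle\nabla P_{\le L}F(t),\nabla w_\sigma(t)\rangle\,dt .
\]
These two relations bound the possible loss of kinetic energy between $\sigma$ and $t_1$. They imply
\begin{equation}\label{eq Balance}
\begin{aligned}
\tfrac14\|U(t_1)\|_4^4\le{}&\tfrac14\|U(\sigma)\|_4^4+|E(U(t_1))-E(U(\sigma))|\\
&+\int_\sigma^{t_1}|\langle\nabla P_{\le L}F(t),\nabla w_\sigma(t)\rangle|\,dt .
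\end{aligned}
\end{equation}
By \eqref{eq Top} we have $N\le1$, so $P_NU=u_N$ and the left side is $\gtrapprox N$.

We average \eqref{eq Balance} over $\sigma\in J$. By Proposition \ref{prop Morawetz} and Lemma \ref{lem Flux}, the first two terms on the right contribute $\lessapprox G^{-1/2}+D^{-1}\lesssim G^{-1/2}$. In the last term we substitute
\begin{equation}\label{eq w}
w_\sigma(t)=P_{\le L}\ell(t)-i\int_{-2M^2}^\sigma e^{i(t-s)\Delta}P_{\le L}F(s)\,ds .
\end{equation}

\textbf{Step 2: The contribution of $\ell$.}
By \eqref{eq Basic} and \eqref{eq ell},
\[
|\langle\nabla P_{\le L}F,\nabla P_{\le L}\ell\rangle|\le\|F\|_1\|\Delta P_{\le L}^2\ell\|_\infty\lessapprox L^2M^{-1}=D^{-8}.
\]
Its integral over $J$ is $\lessapprox D^{-7}$, which is acceptable.

\textbf{Step 3: The contribution of the Duhamel term.}
For $s<t$, the dispersive and Bernstein inequalities give
\[
|\langle\nabla P_{\le L}F(t),e^{i(t-s)\Delta}\nabla P_{\le L}F(s)\rangle|\lesssim\sum_{\substack{K,K'\le L\\K/2\le K'\le2K}}\min\big(K^3,(t-s)^{-3/2}\big)h_K(t)h_{K'}(s).
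\]
The proportion of $\sigma\in J$ with $s<\sigma<t$ is at most $\min(1,(t-s)/G)$. So the averaged contribution of the integral in \eqref{eq w} is at most a multiple of
\[
\sum_{\substack{K,K'\le L\\K/2\le K'\le2K}}\int_Jh_K(t)\,\Sigma_{K,K'}(t)\,dt,
\]
where
\[
\Sigma_{K,K'}(t)=\int_{-2M^2}^t\min\big(K^3,(t-s)^{-3/2}\big)\min\Big(1,\frac{t-s}G\Big)h_{K'}(s)\,ds .
\]
Decompose dyadically according to $t-s\sim\rho$ and apply Lemma \ref{lem H}:
\[
\Sigma_{K,K'}(t)\lessapprox\frac1G\sum_{\rho\le1}\min\big(K^3\rho^{3/2},1\big)+\sum_{\rho\ge1}\rho^{-3/4}\min\Big(1,\frac\rho G\Big)\lesssim\frac{\log L}G+G^{-3/4}.
\]
Thus $\Sigma_{K,K'}\lessapprox G^{-3/4}$.

Finally, $h_K\lesssim A^3K$ by \eqref{eq Basic}, and there are $O(\log D)$ dyadic numbers between $D^{-1}$ and $L$. Hence
\[
\sum_{K\le L}\int_Jh_K\,dt\lesssim A^3GD^{-1}+H(J)\log D\lessapprox1+H(J).
\]
This proves \eqref{eq Double}.
\end{proof}

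\subsection{Bootstrap}
Lemma \ref{lem H} gives $H([-D,0])\lessapprox D^{3/4}$, which just fails to make \eqref{eq Double} contradictory. That bound is attained only if the bubbles are isolated in time. We apply \eqref{eq Double} once to show that they are not, and then a second time to conclude.

\begin{proof}[Proof of Theorem \ref{thm Key}]
Let $Q$ be a non-calm interval of length $G$ in the bisection of $[-D,0]$. Choose an active pair $(t_1,N)$ with $t_1$ interior to $Q$ and $G^{-1/2}<N\le1$. Put $J_Q=[t_1-G,t_1]\subset[-2D,0]$. By \eqref{eq Bubble}, $m(J_Q)\gtrapprox N^{-1}\ge1$. Proposition \ref{prop Double} and the first inequality of Lemma \ref{lem H} then give
\[
m(J_Q)^{-1}\lessapprox N\lessapprox G^{-1/4}m(J_Q)^{1/2}.
\]
That is, $m(J_Q)\gtrapprox G^{1/6}$.

For fixed $G$, the intervals $J_Q$ have bounded overlap. By Proposition \ref{prop Morawetz},
\[
n_G([-D,0])\lessapprox\min\big(DG^{-1},D^{1/2}G^{-1/6}\big).
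\]
We insert this in \eqref{eq Bisect}. The two bounds agree at $G=D^{3/5}$, so
\[
H([-D,0])\lessapprox D^{1/2}+\sum_G\min\big(DG^{-1/2},D^{1/2}G^{1/3}\big)\lesssim D^{7/10}.
\]

Now apply Proposition \ref{prop Double} to the active pair $(0,1)$ with $G=D$. It gives
\[
1\le(A\log D)^CD^{-1/20}
\]
with an absolute constant $C$. Let $D$ be the least dyadic number exceeding $A^{C_1}$. If the absolute constant $C_1$ is large enough, this inequality is false for every $A\ge2$. The contradiction proves the theorem.
\end{proof}

\begin{rmk}[The difference with the two-dimensional problem of \cite{Y}]\label{rmk 2D}
In both dimensions the interaction Morawetz estimate scales so as to allow $D^{1/2}$ bubbles of unit frequency in an interval of length $D$. Two such families, separated by a time $D$, contribute about $D^{1/2}\cdot D^{1/2}\cdot D^{-d/2}$ to the double Duhamel integral. This is a negative power of $D$ when $d=3$, but is of order one when $d=2$. A polynomial bound for the planar quintic equation would need a further idea.
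\end{rmk}

\section{Impossibility of long cascades}\label{sec Cascade}

The numbers $D$ and $M$ are now fixed, and both are bounded by powers of $A$.

\begin{proof}[Proof of Theorem \ref{thm Structure}]
\textbf{Step 1: The set $\TT$.}
Let $\varepsilon=1/(4M^2)$. For each dyadic $K$, choose a maximal $K^{-2}$-separated subset $\TT_K$ of
\[
\{t\in I:\|P_K\ul(t)\|_\infty\ge\varepsilon K\}.
\]
We have $\|\partial_tP_K\ul\|_\infty\lesssim AK^3$. So $\|P_K\ul\|_\infty\ge\varepsilon K/2$ on disjoint intervals of length $c\varepsilon A^{-1}K^{-2}$ around the points of $\TT_K$. By the Bernstein and endpoint Strichartz inequalities,
\[
\frac{\varepsilon^3}A\sum_K\#\TT_K\lesssim\sum_K\|P_K\ul\|_{L^2_tL^\infty_x(\R)}^2\lesssim\sum_KK\|P_Ku(\inf I)\|_2^2\lesssim A^2 .
\]
Thus $\TT=\{\inf I\}\cup\bigcup_K\TT_K$ has $\lessapprox1$ elements.

\textbf{Step 2: The location of the active pairs.}
Let $B=C_2A^2M^2$, where $C_2$ is a large absolute integer. We prove \eqref{eq Location} by downward induction on the finitely many active frequencies. Let $(t,N)$ be active, and apply Theorem \ref{thm Key}.

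In case (i) the claim holds because $\inf I\in\TT$. In case (ii), $N'\ge2N$, and the induction hypothesis gives
\[
\dist(t,\TT)\le2M^2N^{-2}+\tfrac14BN^{-2}\le BN^{-2}.
\]
In case (iii), Bernstein's inequality shows that the frequencies $K\le cN/(AM)$ contribute at most $N/(2M)$ to $\|P_{\le MN}\ul(t')\|_\infty$. Also $\sum_{K\le MN}\varepsilon K=N/(2M)$. Hence $\|P_K\ul(t')\|_\infty\ge\varepsilon K$ for some $K>cN/(AM)$. By the maximality of $\TT_K$,
\[
\dist(t,\TT)\le4DN^{-2}+K^{-2}\le BN^{-2}.
\]

\textbf{Step 3: The number of active frequencies.}
Let $\mu$ be dyadic. Since $\im\langle F,u\rangle=0$, the equation and \eqref{eq Basic} give
\begin{equation}\label{eq Mass}
\Big|\frac d{dt}\|u_{>\mu}\|_2^2\Big|=2\big|\im\langle F,(1-P_{>\mu}^2)u\rangle\big|\lesssim A^4\mu .
\end{equation}
Let $(t,N)$ be active, and choose $t_*\in\TT$ with $|t-t_*|\le BN^{-2}$. Take $\mu=\theta N$, where $\theta$ is dyadic and comparable to a small absolute multiple of $\eta^2A^{-4}B^{-1}$. By Bernstein's inequality,
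\[
\|u_{>\mu}(t)\|_2^2\ge\|u_N(t)\|_2^2\gtrsim\eta^2N^{-1}.
\]
By \eqref{eq Mass} and the choice of $\theta$, we also have $\|u_{>\mu}(t_*)\|_2^2\gtrsim\eta^2N^{-1}$. The frequencies above $CA^2\eta^{-2}N$ carry at most half of this mass. Consequently
\[
\int_{\theta N\le|\xi|\le CA^2\eta^{-2}N}|\xi|\,|\hat u(t_*,\xi)|^2\,d\xi\gtrsim\theta\eta^2 .
\]
As $N$ varies, each $\xi$ lies in $O(\log A)$ of these annuli. Since $\|u(t_*)\|_{\Hh}\le A$, each point of $\TT$ can serve $\lessapprox1$ frequencies. As $\#\TT\lessapprox1$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm Main}]
Cut $I$ at all the points $t_*+jN^{-2}$ that lie in it, where $t_*\in\TT$, $N$ is an active frequency, and $j$ is an integer with $|j|\le B$. By Theorem \ref{thm Structure}, this produces $\lessapprox1$ intervals.

Let $J$ be one of them, and let $(t,N)$ be active with $t$ interior to $J$. By \eqref{eq Location}, $J$ lies between two consecutive points of one of the grids of spacing $N^{-2}$. So $N\le|J|^{-1/2}$, which means that $J$ is calm.

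Summing Proposition \ref{prop Calm}(ii) over these intervals gives $\|\Dh F\|_{L^1_tL^2_x(I)}\lessapprox1$. In view of \eqref{eq Str}, this proves \eqref{eq Main}.
\end{proof}

\section{Growth of the critical norm}\label{sec Growth}

\begin{proof}[Proof of Corollary \ref{cor Growth}]
Write $T=T_{max}$ and $Z(J)=\|u\|_{L^8_tL^4_x(J)}$. The product rule gives
\[
\big\|\Dh F\big\|_{L^{8/5}_tL^{4/3}_x(J)}\lesssim Z(J)^2\big\|\Dh u\big\|_{L^{8/3}_tL^4_x(J)} .
\]
If $Z([0,T))$ were finite, subdivision and the Strichartz estimates would therefore bound the $L^5_{t,x}$ norm on $[0,T)$. So $Z([0,T))=\infty$ in both cases of the corollary.

Set $\Theta(t)=-\log(T-t)$ in case (i), and $\Theta(t)=\log t$ in case (ii). Fix a small absolute constant $\epsilon$, and choose $t_0\in(0,T)$ with $\|e^{it\Delta}u_0\|_{L^8_tL^4_x([t_0,T))}\le\epsilon$. Given $t\in(t_0,T)$, let
\[
A=2+\|u\|_{L^\infty_t\Hh_x([0,t])}.
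\]
By Theorem \ref{thm Main}, $[t_0,t]$ is a union of $\lessapprox1$ intervals $[t_1,t_2]$ with $Z([t_1,t_2])\le\epsilon$. We claim that each of them satisfies
\begin{equation}\label{eq Step}
\Theta(t_2)-\Theta(t_1)\le C_3\log A
\end{equation}
for a large absolute constant $C_3$. Summing \eqref{eq Step} gives $\Theta(t)-\Theta(t_0)\le A^C$, which implies the corollary.

Suppose that \eqref{eq Step} fails. For $t'\in[t_2,T)$ let
\[
z(t')=-i\int_0^{t_1}e^{i(t'-s)\Delta}F(s)\,ds=e^{i(t'-t_1)\Delta}u(t_1)-e^{it'\Delta}u_0 .
\]
Then $\|z(t')\|_3\lesssim A$. By \eqref{eq Disp}, $\|z(t')\|_\infty$ is $O(A^3(t_2-t_1)^{-1/2})$ in case (i) and $O(A^3t_1(t')^{-3/2})$ in case (ii). Interpolating and integrating in time, we obtain
\[
\|z\|_{L^8_tL^4_x([t_2,T))}\lesssim A^{3/2}\Big(\frac{T-t_2}{t_2-t_1}\Big)^{1/8}\qquad\text{or}\qquad A^{3/2}\Big(\frac{t_1}{t_2}\Big)^{1/4},
\]
respectively. Since \eqref{eq Step} fails, this norm is at most $\epsilon$ once $C_3$ is large. Duhamel's formula and Lemma \ref{lem Kato} now give
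\[
Z([t_2,t'])\le2\epsilon+C\big(\epsilon+Z([t_2,t'])\big)^3\qquad\text{for }t_2\le t'<T .
\]
By continuity, $Z([t_2,T))\le3\epsilon$. This contradicts $Z([0,T))=\infty$.
\end{proof}

\end{document}
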